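\documentclass[10pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\pE}{\mathbb{E}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\pQ}{\mathbb{Q}}
\newcommand{\Qt}{\widetilde{\mathbb{Q}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Pb}{\overline{\mathbb{P}}}
\newcommand{\Nh}{\widehat{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\suc}{\operatorname{suc}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\eps}{\varepsilon}

\begin{document}

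\title[A direct product theorem for streaming memory]{A strong direct product theorem for streaming memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the memory needed to evaluate a function on $k$ independent data streams that arrive in parallel, each made of $n$ independent updates. The known general bound loses a factor $n$ in memory and does not cover small success probabilities. We prove a strong direct product theorem that loses a factor $O(\log^2 n)$. If $m$ bits of average memory give success probability at most $\gamma$ on one stream, then with about $km/\log^2 n$ bits all $k$ answers are correct with probability at most $(\gamma+\eta)^{k/10}$, for any fixed $\eta>0$ and $m\gg\log^3n$. More generally, the number of correct answers obeys the Chernoff bound for independent trials, with the exponent divided by $10$. The function is arbitrary, and no bound depends on the size of the alphabets. As an application, we extend the theorem to Markov chains and other finite-state sources.
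\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A streaming algorithm reads its input once, one update at a time, and keeps a short summary of what it has seen. Such algorithms are often run on many streams at once, for instance one for each user or each sensor. Treating $k$ independent streams separately multiplies the memory by $k$. If each stream is handled correctly with probability $\gamma$, then all of them are handled correctly with probability $\gamma^k$. It is natural to ask whether a joint summary can do much better. A \emph{direct sum theorem} says that it cannot save memory at a fixed success probability. A \emph{strong direct product theorem} says more: even with almost $k$ times the memory, the success probability decays exponentially in $k$. Exponential decay is known for two-prover games \cite{raz}, for query complexity \cite{drucker} and for communication complexity \cite{jpy,brwy}.

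Much less is known for memory. Rao and Sinha \cite{raosinha} studied the direct sum question for streams of $n$ independent updates. They proved that if one stream requires average memory $\mathsf M=\Omega(n)$, then $k$ streams require $\Omega(k\mathsf M/n)$. This gives nothing in the usual regime, where the memory is much smaller than the length of the stream. Sharp direct sum results have since been obtained for particular problems, such as majority \cite{bgw} and approximate counting \cite{ahny}, by lower bounding an information cost. The streaming XOR lemma of \cite{assadi} gives exponential decay for every Boolean function, but there the streams arrive one after the other and the memory does not grow with $k$. To our knowledge, the strong direct product problem for parallel streams has remained open.

Our main contribution is to solve this problem for independent updates, up to a factor $O(\log^2n)$ in memory. Theorem~\ref{thm:main} applies to every function, and its only hypothesis is a memory lower bound for one stream, however that bound was obtained. It controls the whole upper tail of the number of correct answers, with an exponent within a factor $10$ of the one for independent trials.

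As in earlier direct product proofs, we condition on the event that many answers are correct and then look at a typical stream. Two obstacles are specific to memory. The first is that conditioning lets the future depend on parts of the past that the algorithm has forgotten, so the conditioned memory states do not form a Markov chain. We show that once a random set of other streams is revealed, the total departure from the Markov property, summed over all $n$ steps, is small for a typical stream. The second is that the resulting chain still has the full memory of the $k$-stream algorithm. We compress it by storing only $O(\log n)$ past states and redrawing the forgotten input from its conditional law when it is needed.

Section~\ref{sec:model} describes the model and reviews earlier results. Section~\ref{sec:main} states the theorem and the three propositions behind it. Section~\ref{sec:app} derives consequences for memory lower bounds, algorithms with advice and dependent updates. The proofs are collected in Appendix~\ref{sec:proofs}, and the standard tools they use are stated in Appendix~\ref{sec:tech}.

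\section{Notations}

We write $[a:b]$ for the set of integers from $a$ to $b$, $[b]:=[1:b]$ and $x_{a:b}:=(x_a,\dots,x_b)$. The length of a binary string $s$ is $|s|$, and $\|\cdot\|$ is the Euclidean norm. Logarithms are natural unless a base is shown. The stream length is $n\ge2$, and
\[
L:=\lceil\log_2n\rceil+1.
\]
Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $D$, with the underlying law as a subscript when needed. For $p\in[0,1]$ and $q\in(0,1)$,
\[
\kl(p,q):=p\log\frac pq+(1-p)\log\frac{1-p}{1-q}.
\]
A single stream is $X=X_{1:n}$. When there are $k$ streams, $X^i_t$ is letter $t$ of stream $i$. For $T\subset[k]$ we set $T^c:=[k]\setminus T$, $X^T_t:=(X^i_t)_{i\in T}$ and $X^T:=X^T_{1:n}$.

\section{Streaming programs}\label{sec:model}

We first define the model and the memory measure, and then explain what earlier methods give.

\subsection{Definitions}

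Let $\mathsf X_1,\dots,\mathsf X_n$ and $\mathsf Y$ be finite sets, let $f:\mathsf X_1\times\dots\times\mathsf X_n\to\mathsf Y$, and let $\mu$ be the law of a stream. Until Section~\ref{sec:sources} we assume the following.
\begin{itemize}
\item[(\textbf{A1})] $\mu=\mu_1\otimes\dots\otimes\mu_n$, where $\mu_t$ has full support on $\mathsf X_t$.
\end{itemize}
Under $\pP$, the streams $X^1,\dots,X^k$ are independent with law $\mu$. A \emph{program for $k$ streams} starts from the empty string $M_0$ and computes binary strings
\[
M_t=\tau_t(M_{t-1},X^1_t,\dots,X^k_t),\qquad t\in[n].
\]
It then returns $o_1(M_n),\dots,o_k(M_n)\in\mathsf Y$. The maps $\tau_t$ and $o_i$ are arbitrary. The number of correct answers is
\[
V:=\#\{i\in[k]:o_i(M_n)=f(X^i)\}.
\]
The program \emph{has memory $S$} if $n^{-1}\sum_{t=1}^n|M_t|\le S$ on every input. This holds in particular if no state has more than $S$ bits. We denote by $\suc(f,m)$ the largest probability of a correct answer among programs for one stream with memory $m$.

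A \emph{randomized} program is a program drawn at random independently of the input, so its coins are not charged to the memory. By fixing the coins, upper bounds on success probabilities extend to randomized programs all of whose realizations have the given memory.

Memory is averaged, as in \cite{raosinha}. The next example shows that hardness with respect to peak memory would not suffice.

\begin{example}\label{ex:peak}
Each letter is a uniform triple $(\theta_t,u_t,j_t)\in[n-1]\times\{0,1\}^d\times[d]$. With $\theta=\theta_1$, let $f$ be bit $j_{\theta+1}$ of $u_\theta$. Conditioning on $\theta$ and applying Fano's inequality shows that success probability $2/3$ requires a state of $\Omega(d)$ bits. For $k$ streams, store the $k$ values of $\theta$ and the answers found so far, and keep each string $u_\theta$ for one step. If $k\ge6n\log n$, then with probability at least $1-1/n$ no value of $\theta$ occurs more than $2k/(n-1)$ times. States of $O(k\log n+kd/n)$ bits then suffice. For large $d$, a factor of order $n$ is therefore really lost for peak memory.
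\end{example}

\subsection{Direct sums and direct products for streams}

The usual route to a direct sum theorem places the real input in one coordinate and simulates the others. The result is a randomized algorithm whose states are large but carry little information about the real input. Braverman, Garg and Woodruff \cite{bgw} measure this information by $\sum_{s\le t}I(M_t;X_s\mid M_{s-1})$; see \cite{multipass} for several passes. This yields a direct sum theorem for any problem whose information cost can be bounded below. To start from a memory lower bound instead, one has to compress the states. The simulation theorem of \cite{raosinha} turns transitional information $I$ into average memory $O(n(I+1))$, which is the source of the factor $n$.

The direct product theorems of \cite{jpy,brwy} condition a communication protocol on success and show that a typical coordinate is still close to a protocol. Revealing part of the other coordinates is a standard step in such arguments \cite{raz,bbcr}. In a protocol, however, each message may depend on the entire transcript. For a stream the transcript is $(M_1,\dots,M_t)$, and keeping it again costs a factor $n$. The two-party theorems can also be applied across a single cut of the stream, but only to functions that are hard across that cut.

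\section{The direct product theorem}\label{sec:main}

We state the result in Section~\ref{sec:statement}. Sections~\ref{sec:markov}--\ref{sec:compress} then turn a program for $k$ streams into a program for one stream in three steps.

\subsection{Main result}\label{sec:statement}

\begin{thm}\label{thm:main}
There is a universal constant $C$ such that the following holds under \textup{(\textbf{A1})}. Let $k\ge1$, $S\ge0$ and $\eta\in(0,1)$. Set
\begin{equation}\label{eq:m}
m:=C\eta^{-5}L^2\Big\{\frac Sk+\log\frac n\eta\Big\},\qquad q:=\suc(f,m)+\eta,
\end{equation}
and assume that $q<1$. Then every program for $k$ streams with memory $S$ satisfies
\begin{equation}\label{eq:main}
\pP(V\ge pk)\le\exp\Big(-\frac k{10}\kl(p,q)\Big),\qquad p\in[q,1].
\end{equation}
In particular, $\pP(V=k)\le q^{k/10}$.
\end{thm}

The proof is in Section~\ref{proof:main}.

\begin{rem}
Running $k$ copies of an optimal program with memory $m$, and storing their states with a prefix code, uses memory $k(2m+1)$. Then $V$ is binomial with parameter $\gamma=\suc(f,m)$, and its upper tail has exponential rate $\kl(p,\gamma)$. The form of \eqref{eq:main} is thus optimal up to the constant $10$, the slack $\eta$ and the loss in \eqref{eq:m}. We do not know whether the factor $L^2$ can be removed. The theorem concerns one pass, and it does not cover search problems with many valid answers.
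\end{rem}

\subsection{Markov approximation of the conditioned program}\label{sec:markov}

Fix a program for $k$ streams and an event $W$ with $\pP(W)=e^{-\delta k}>0$. Set $\pQ:=\pP(\cdot\mid W)$, so that $D(\pQ\|\pP)=\delta k$. We would like to replace $(X^i_t,M_t)_t$ under $\pQ$ by the Markov chain with the same one-step transitions. Done directly, this can fail for almost every $i$.

\begin{example}\label{ex:pad}
Let the letters be uniform bits and let $f(x)=x_1$. The program stores $X^i_1\oplus X^k_1$ for each $i$, and at the last step it adds $X^k_n$ to every stored bit. On $W=\{X^k_n=X^k_1\}$ all answers are correct, and $\delta=(\log2)/k$. Under $\pQ$ the letter $X^k_n$ is independent of $M_{n-1}$, so for $i<k$ the Markov chain returns a bit independent of $X^i_1$. One bit of conditioning has affected $k-1$ streams. Revealing any one stream repairs this, because that stream and $M_{n-1}$ together determine $X^k_1$.
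\end{example}

We therefore reveal a random set of streams. Let $\pi$ be a uniform permutation of $[k]$, and let $\ell$ be independent and uniform on $[0:\lceil k/2\rceil-1]$. Put $T:=\{\pi(1),\dots,\pi(\ell)\}$ and $i:=\pi(\ell+1)$. Given $(T,i)$, draw $z$ from the law of $X^T$ under $\pQ$, and set $\omega:=(T,i,z)$. Define
\begin{align*}
\tilde q_t(x,s'\mid x_{1:t-1},s)&:=\pQ(X^i_t=x,M_t=s'\mid X^i_{1:t-1}=x_{1:t-1},M_{t-1}=s,X^T=z),\\
q_t(x,s'\mid s)&:=\pQ(X^i_t=x,M_t=s'\mid M_{t-1}=s,X^T=z),
\end{align*}
and factor $q_t(x,s'\mid s)=q_t(x\mid s)\,q_t(s'\mid s,x)$. These kernels depend on $\omega$. They are chosen arbitrarily where the conditioning event is null.

We consider three laws for $(\omega,X_{1:n},M_{0:n})$, where $X$ is now a single stream. In all three, $\omega$ is drawn as above and $M_0$ is empty. The pair $(X_t,M_t)$ is then drawn from
\begin{equation}\label{eq:laws}
\Qt:\ \tilde q_t(x,s'\mid X_{1:t-1},M_{t-1}),\qquad
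\Qb:\ q_t(x,s'\mid M_{t-1}),\qquad
\Pb:\ \mu_t(x)\,q_t(s'\mid M_{t-1},x).
\end{equation}
The first law preserves the answers and the second has small information. The third can be run on a real input, since under $\Pb$ the stream $X$ has law $\mu$ and is independent of $\omega$.

For a family $U$ of letters, let $\mu_U$ be its law under $\pP$. For a law $\nu$ and a random variable $Z$, define the \emph{deficit}
\[
\Delta_\nu(U\mid Z):=\sum_{\zeta}\nu(Z=\zeta)\,D\big(\nu(U\in\cdot\mid Z=\zeta)\,\big\|\,\mu_U\big).
\]

\begin{proposition}\label{prop:markov}
Assume \textup{(\textbf{A1})}. Then
\begin{enumerate}[label=(\roman*)]
\item $\Qt\big(o_i(M_n)=f(X)\big)=\pE_\pQ[V]/k$;
\item $D(\Qt\|\Qb)\le4\delta$ and $D(\Qt\|\Pb)\le6\delta$;
\item for all $0\le a<c\le n$, $\ \Delta_{\Qb}(X_{a+1:c}\mid M_a,M_c,\omega)\le2\delta+2H_\pQ(M_c)/k$.
\end{enumerate}
\end{proposition}

The proof is in Section~\ref{proof:markov}. The bounds in (ii) do not depend on $n$ or on the memory, and their sum gives the constant $10$ in \eqref{eq:main}.

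\subsection{Running the chain on a real input}\label{sec:kill}

A \emph{Markov program} consists of a random variable $\omega$ independent of $X\sim\mu$, states $N_0,\dots,N_n$ and an answer $o(\omega,N_n)$, all with finitely many values. The state $N_0$ is constant. Given $(\omega,X,N_{0:t-1})$, the state $N_t$ is drawn from a kernel that depends only on $(\omega,N_{t-1},X_t)$. The size of the states is not restricted.

Under $\Pb$, the sequence $(M_t)_t$ is a Markov program. However, Proposition~\ref{prop:markov}(iii) holds under $\Qb$, and it does not transfer to $\Pb$ even if the two laws are close. On a rare event, the states could devote all their bits to the one real stream. We exclude such events by letting the program track a rounded likelihood ratio. Set $\Lambda_0:=1$ and
\begin{equation}\label{eq:lambda}
\Lambda_t:=\frac1n\Big\lceil n\Lambda_{t-1}\frac{\mu_t(X_t)}{q_t(X_t\mid M_{t-1})}\Big\rceil,
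\end{equation}
with the value $\infty$ from the first time a denominator vanishes. For an integer $K\ge2$, define
\[
N_t:=\begin{cases}(M_t,\Lambda_t)&\text{if }\max_{s\le t}\Lambda_s\le K,\\ \dagger&\text{otherwise,}\end{cases}
\qquad\Kk:=\{N_n=\dagger\}.
\]
Under $\Pb$ this is again a Markov program. Its answer is $o_i(M_n)$ outside $\Kk$ and a fixed element of $\mathsf Y$ on $\Kk$.

\begin{proposition}\label{prop:kill}
Assume \textup{(\textbf{A1})}. Then $\Qb(\Kk)\le2/K$ and, for all $0\le a<c\le n$,
\[
I_{\Pb}(N_c;X_{a+1:c}\mid N_a,\omega)\le K\{2\delta+2H_\pQ(M_c)/k+2\}+2\log(nK).
\]
\end{proposition}

The proof is in Section~\ref{proof:kill}.

\subsection{Compression by backward sampling}\label{sec:compress}

It remains to convert information into memory. By one-shot channel simulation \cite{harsha,lielgamal}, someone who knows $N_a$ and $X_{a+1:c}$ can sample $N_c$ and describe it, relative to $N_a$, with about $I(N_c;X_{a+1:c}\mid N_a)$ bits. If $a=c-1$ at every step, decoding the current state requires all the earlier descriptions. If $c-a$ is large, the letters $X_{a+1:c}$ are no longer available.

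We use long intervals and replace the missing letters by a draw from their conditional law given the two endpoints. Redrawing the past in this way is the device behind backward simulation in particle smoothing \cite{godsill}. The intervals follow a binary counter, as in \cite{bentley}. Fix a shift $u\in[0:2^{L-1}-1]$. For $t\in[n]$, let $2^{v(t)}$ be the largest power of two dividing $t+u$, and set
\[
a(t):=\max\{0,\,t-2^{v(t)}\},\qquad\Cc(0):=\{0\},\qquad\Cc(t):=\{t\}\cup\Cc(a(t)).
\]
At time $t$ we keep the states indexed by $\Cc(t)$. State $c\in[n]$ is thus kept for $w_c:=\#\{t\in[n]:c\in\Cc(t)\}$ steps.

\begin{lemma}\label{lem:schedule}
For every shift $u$,
\begin{enumerate}[label=(\roman*)]
\item $\Cc(a(t))=\{c\in\Cc(t-1):c\le a(t)\}$ for all $t\in[n]$;
\item each $s\in[n]$ lies in at most $L$ of the intervals $[a(t)+1:t]$;
\item $w_c\ge1$ for all $c$, and $\sum_cw_c\le nL$.
\end{enumerate}
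Moreover, for any $h_1,\dots,h_n\ge0$ there is a shift such that $\sum_cw_ch_c\le L\sum_ch_c$.
\end{lemma}

One update is given in Algorithm~\ref{alg:update}. All conditional laws in it refer to the Markov program being compressed, for the given $\omega$.

\begin{algorithm}
\caption{Update at time $t$, with $a=a(t)$}\label{alg:update}
\begin{algorithmic}[1]
\Require $(\Nh_c)_{c\in\Cc(t-1)}$ and $X_t$
\State Draw $\Nh^-_t$ from the transition kernel at $(\Nh_{t-1},X_t)$.
\State Erase the stored states $\Nh_c$ with $c>a$.
\State Draw $\Xi_t$ from the law of $X_{a+1:t}$ given $(N_a,N_t)=(\Nh_a,\Nh^-_t)$.
\State Draw $\Nh_t$ from the law of $N_t$ given $(N_a,X_{a+1:t})=(\Nh_a,\Xi_t)$.
\State Store a description of $\Nh_t$ relative to $\Nh_a$, and discard $\Nh^-_t$ and $\Xi_t$.
\end{algorithmic}
\end{algorithm}

Each update perturbs the dependence between the state and the true input, and there are $n$ updates. We bound the error of an update by the product of a forward martingale increment and a backward martingale increment, in the spirit of \cite{lyonszheng}. Both are square summable. The total error is then small once the algorithm is applied to $O(L)$ independent copies of the program taken together.

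\begin{proposition}\label{prop:compress}
Assume \textup{(\textbf{A1})}. Consider a Markov program that is correct with probability at least $\gamma_0$. For any shift, set
\[
J:=\frac1n\sum_{c=1}^nw_c\big\{I(N_c;X_{a(c)+1:c}\mid N_{a(c)},\omega)+1\big\}.
\]
Then $\suc(f,17L\eps^{-3}J)\ge\gamma_0-2\eps$ for every $\eps\in(0,1)$.
\end{proposition}

Lemma~\ref{lem:schedule} and Proposition~\ref{prop:compress} are proved in Section~\ref{proof:compress}.

\section{Applications}\label{sec:app}

The corollaries of this section are proved in Section~\ref{proof:cor}.

\subsection{Memory lower bounds and advice}

Let $\mathsf M_\eps(f)$ be the least memory $m$ such that $\suc(f,m)\ge1-\eps$.

\begin{corollary}\label{cor:memory}
Assume \textup{(\textbf{A1})} and let $\eps\in(0,1)$. If a program for $k$ streams with memory $S$ gives $k$ correct answers with probability greater than $(1-\eps/2)^{k/10}$, then
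\[
S\ge k\Big\{\frac{\eps^5\,\mathsf M_\eps(f)}{32\,CL^2}-\log\frac{2n}\eps\Big\}.
\]
\end{corollary}

Exponential decay also allows us to give the program information about the future. A program with $\alpha k$ bits of \emph{advice} is a family of at most $2^{\alpha k}$ programs, one of which is selected by an arbitrary function of all $k$ streams.

\begin{corollary}\label{cor:advice}
In the setting of Theorem~\ref{thm:main}, a program with memory $S$ and $\alpha k$ bits of advice satisfies $\pP(V\ge pk)\le\exp(-k\{\kl(p,q)/10-\alpha\log2\})$ for all $p\in[q,1]$.
\end{corollary}

Thus $o(k)$ bits of advice, however they are computed, do not raise the proportion of correct answers above $q+o(1)$.

\subsection{Finite-state sources}\label{sec:sources}

Independence of the updates may be relaxed as follows.
\begin{itemize}
\item[(\textbf{A2})] There are an integer $\sigma\ge0$ and states $\Theta_t=\psi_t(\Theta_{t-1},X_t)\in\{0,1\}^\sigma$, with $\Theta_0$ constant, such that the law of $X_t$ given $X_{1:t-1}$ is $\mu_t(\cdot\mid\Theta_{t-1})$.
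\end{itemize}
A Markov chain on a finite set $\mathsf X$ satisfies (\textbf{A2}) with $\sigma=\lceil\log_2\#\mathsf X\rceil$. No mixing condition is involved.

\begin{corollary}\label{cor:sources}
Theorem~\ref{thm:main} holds under \textup{(\textbf{A2})} in place of \textup{(\textbf{A1})}, with $S/k$ replaced by $S/k+\sigma$ and $C$ by $C+1$ in \eqref{eq:m}.
\end{corollary}

\appendix

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

\begin{lemma}\label{lem:deficit}
Deficits are nonnegative. For disjoint families of letters, they satisfy
\begin{enumerate}[label=(\roman*)]
\item $\Delta(U,U'\mid Z)=\Delta(U\mid Z)+\Delta(U'\mid U,Z)$;
\item $\Delta(U\mid Z,Z')-\Delta(U\mid Z)=I(U;Z'\mid Z)\in[0,H(Z')]$;
\item $\sum_j\Delta(U_j\mid Z)\le\Delta((U_j)_j\mid Z)$.
\end{enumerate}
Furthermore, let $\nu,\nu'$ be laws of $(U,Z)$ with $\rho\nu\le K\nu'$, where $0<\rho\le1<K$. Then
\begin{equation}\label{eq:domination}
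\rho\,\Delta_\nu(U\mid Z)\le K\{\Delta_{\nu'}(U\mid Z)+\log2\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta(U\mid Z)=\pE[-\log\mu_U(U)]-H(U\mid Z)$, and the first term is additive over disjoint families. This gives (i) and (ii), which together give (iii). For \eqref{eq:domination}, write $\nu'$ as a mixture of $\nu$, with weight $\rho/K$, and another law. Let $Z'$ indicate the component. By (ii),
\[
(\rho/K)\,\Delta_\nu(U\mid Z)\le\Delta_{\nu'}(U\mid Z,Z')\le\Delta_{\nu'}(U\mid Z)+\log2.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:markov}}\label{proof:markov}

Deficits and informations without a subscript are taken under $\pQ$, for fixed $(T,i)$. The symbol $\pE_{T,i}$ denotes the average over $(T,i)$. The index $i$ is uniform on $[k]$. Given $T$, it is uniform on $T^c$, and $\#T^c\ge k/2$.

\smallskip\noindent\emph{Proof of (i).}
By induction on $t$, the law of $(X_{1:t},M_{t-1},M_t)$ under $\Qt(\cdot\mid\omega)$ is the law of $(X^i_{1:t},M_{t-1},M_t)$ under $\pQ(\cdot\mid X^T=z)$. Indeed, the two laws of $(X_{1:t-1},M_{t-1})$ agree by the induction hypothesis, and $\tilde q_t$ is the corresponding conditional law. Take $t=n$ and average over $\omega$.

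\smallskip\noindent\emph{Proof of (ii).}
For $T\subset[k]$ and $i\notin T$, define
\[
d(T):=\sum_{t=1}^n\Delta(X^{T^c}_t\mid M_{t-1},X^T),\qquad
b(T,i):=\sum_{t=1}^n\Delta(X^i_t\mid M_{t-1},X^T,X^i_{1:t-1}).
\]
By Lemma~\ref{lem:deficit}(i),
\[
\sum_{t=1}^n\Delta(X^{T^c}_t\mid X^{T^c}_{1:t-1},X^T)=\Delta(X^{T^c}\mid X^T)\le D(\pQ\|\pP)=\delta k.
\]
The pair $(X^{T^c}_{1:t-1},X^T)$ determines $M_{t-1}$ and each $X^i_{1:t-1}$. Lemma~\ref{lem:deficit}(ii) and (iii) therefore give
\begin{equation}\label{eq:db}
0\le d(T)\le\delta k,\qquad\sum_{i\notin T}b(T,i)\le\delta k,\qquad\text{and hence}\quad\pE_{T,i}\,b(T,i)\le2\delta.
\end{equation}
Next set
\[
e(T,i):=\sum_{t=1}^nI(X^{T^c}_t;X^i_{1:t-1}\mid M_{t-1},X^T).
\]
By Lemma~\ref{lem:deficit}(ii) and then (i),
\begin{align*}
e(T,i)+d(T)&=\sum_{t=1}^n\Delta(X^{T^c}_t\mid M_{t-1},X^T,X^i_{1:t-1})\\
&=b(T,i)+\sum_{t=1}^n\Delta(X^{T^c\setminus\{i\}}_t\mid M_{t-1},X^T,X^i_{1:t})
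\le b(T,i)+d(T\cup\{i\}).
\end{align*}
The last step adds $X^i_{t+1:n}$ to the conditioning. With $h:=\lceil k/2\rceil$, the average over $\ell$ telescopes:
\[
\pE_{T,i}[d(T\cup\{i\})-d(T)]=\frac1h\,\pE\big[d(\{\pi(1),\dots,\pi(h)\})-d(\emptyset)\big]\le\frac{\delta k}h\le2\delta.
\]
Together with \eqref{eq:db}, this yields $\pE_{T,i}\,e(T,i)\le4\delta$.

By \eqref{eq:laws} and the equality of marginals established in (i),
\[
D(\Qt\|\Qb)=\pE_{T,i}\sum_{t=1}^nI\big((X^i_t,M_t);X^i_{1:t-1}\mid M_{t-1},X^T\big).
\]
Given $(M_{t-1},X^T)$, the pair $(X^i_t,M_t)$ is a function of $X^{T^c}_t$. Hence $D(\Qt\|\Qb)\le\pE_{T,i}\,e(T,i)\le4\delta$. In the same way,
\[
D(\Qt\|\Pb)-D(\Qt\|\Qb)=\sum_{t=1}^n\pE_{\Qt}\log\frac{q_t(X_t\mid M_{t-1})}{\mu_t(X_t)}
=\pE_{T,i}\sum_{t=1}^n\Delta(X^i_t\mid M_{t-1},X^T),
\]
which is at most $\pE_{T,i}\,b(T,i)\le2\delta$.

\smallskip\noindent\emph{Proof of (iii).}
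Fix $T$. We realize the chains for all $i\notin T$ on one space, so that they share the same states. Define a law $\nu$ as follows. Draw $X^T$ as under $\pQ$. Then, for $t=1,\dots,n$, draw $X^{T^c}_t$ from $\pQ(X^{T^c}_t\in\cdot\mid M_{t-1},X^T)$ and compute $M_t$ with $\tau_t$.

By induction on $t$, the vector $(X^T,M_{t-1},X^{T^c}_t,M_t)$ has the same law under $\nu$ and $\pQ$. For each $i\notin T$, the law of $(X^i,M_{0:n})$ under $\nu(\cdot\mid X^T=z)$ is $\Qb(\cdot\mid\omega=(T,i,z))$. For $t>a$, the variables $(M_a,X^{T^c}_{a+1:t-1},X^T)$ determine $M_{t-1}$. Under $\nu$, the conditional law of $X^{T^c}_t$ given these variables depends only on $(M_{t-1},X^T)$. Consequently,
\[
\Delta_\nu(X^{T^c}_{a+1:c}\mid M_a,X^T)=\sum_{t=a+1}^c\Delta(X^{T^c}_t\mid M_{t-1},X^T)\le d(T)\le\delta k.
\]
By Lemma~\ref{lem:deficit}(iii) and (ii),
\[
\sum_{i\notin T}\Delta_\nu(X^i_{a+1:c}\mid M_a,M_c,X^T)\le\Delta_\nu(X^{T^c}_{a+1:c}\mid M_a,M_c,X^T)\le\delta k+H_\pQ(M_c).
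\]
Divide by $\#T^c\ge k/2$ and average over $T$. \qed

\subsection{Proof of Proposition~\ref{prop:kill}}\label{proof:kill}

Under $\Qb$, the ratio $\mu_t(X_t)/q_t(X_t\mid M_{t-1})$ has conditional mean at most $1$ given the past. The rounding in \eqref{eq:lambda} adds at most $1/n$. Thus $\Lambda_t+1-t/n$, $t\in[0:n]$, is a nonnegative supermartingale started at $2$. The maximal inequality gives $\Qb(\Kk)\le2/K$.

Write $U:=X_{a+1:c}$, $A:=\{N_c\ne\dagger\}$ and $\rho:=\Pb(A)$. Under $\Pb$, the family $U$ has law $\mu_U$ and is independent of $(N_a,\omega)$. Hence $\Delta_{\Pb}(U\mid N_a,\omega)=0$, and Lemma~\ref{lem:deficit}(ii) gives
\begin{align}
I_{\Pb}(N_c;U\mid N_a,\omega)&=\Delta_{\Pb}(U\mid N_a,N_c,\omega)\notag\\
&=(1-\rho)\,\Delta_{\Pb(\cdot\mid A^c)}(U\mid N_a,\omega)+\rho\,\Delta_{\Pb(\cdot\mid A)}(U\mid M_a,M_c,\Lambda_a,\Lambda_c,\omega).\label{eq:split}
\end{align}
A term of weight zero is omitted. The first term is at most $\Delta_{\Pb}(U\mid N_a,\omega,\mathbf 1_A)\le\log2$. On $A$, each of $\Lambda_a$ and $\Lambda_c$ takes at most $nK$ values. The second term is therefore at most
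\[
\rho\,\Delta_{\Pb(\cdot\mid A)}(U\mid M_a,M_c,\omega)+2\log(nK).
\]
Since \eqref{eq:lambda} rounds upwards, on $A$ we have
\[
\prod_{t=1}^c\frac{\mu_t(X_t)}{q_t(X_t\mid M_{t-1})}\le\Lambda_c\le K.
\]
By \eqref{eq:laws}, it follows that $\rho\,\Pb(\cdot\mid A)\le K\Qb$ as measures on $(\omega,X_{1:c},M_{0:c})$. Inequality \eqref{eq:domination} and Proposition~\ref{prop:markov}(iii) now give
\[
\rho\,\Delta_{\Pb(\cdot\mid A)}(U\mid M_a,M_c,\omega)\le K\{2\delta+2H_\pQ(M_c)/k+\log2\}.
\]
Insert these bounds in \eqref{eq:split} and use $(K+1)\log2\le2K$. \qed

\subsection{Proof of Proposition~\ref{prop:compress}}\label{proof:compress}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
We have $1\le t+u<2^L$, so $v(t)\in[0:L-1]$. When $a(t)>0$, the integer $a(t)+u$ is obtained from $t+u$ by clearing its lowest nonzero bit. In that case it is also obtained from $t-1+u$ by clearing the $v(t)$ lowest bits one at a time, so $a(t)\in\Cc(t-1)$. This inclusion is trivial when $a(t)=0$. Since $\Cc(t-1)$ is the decreasing orbit of $t-1$ under $a$, (i) follows.

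The intervals $[a(t)+1:t]$ with a given value of $v(t)$ are disjoint, which proves (ii). The value of $v$ increases strictly along the nonzero elements of an orbit, so $\Cc(t)$ has at most $L$ nonzero elements. Together with $c\in\Cc(c)$, this proves (iii).

Finally, if $c\ge1$ and $c\in\Cc(t)$, then $c+u$ is obtained from $t+u$ by clearing low bits. Hence $c\le t<c+2^{v(c)}$ and $w_c\le2^{v(c)}$. For a uniform shift, $c+u$ is uniform modulo $2^{L-1}$, so $2^{v(c)}$ has mean $(L-1)/2+1\le L$. The last claim follows by averaging.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compress}]
In Steps 1 to 3 we fix $\omega$. Let $I_c$ be the value of $I(N_c;X_{a(c)+1:c}\mid N_{a(c)})$ for the given program and this $\omega$.

\smallskip\noindent\emph{Step 1: independent copies.}
Let $r:=\lceil L/\eps^2\rceil$. Run $r$ copies $N^1,\dots,N^r$ of the program on the same input, conditionally independently. For $a<c$, the variables $N^j_c$ are independent given $(N^{1:r}_a,X_{a+1:c})$, and the conditional law of $N^j_c$ depends only on $(N^j_a,X_{a+1:c})$. By subadditivity of entropy, with $a=a(c)$,
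\begin{equation}\label{eq:copies}
I(N^{1:r}_c;X_{a+1:c}\mid N^{1:r}_a)\le\sum_{j=1}^r\big\{H(N^j_c\mid N^j_a)-H(N^j_c\mid N^j_a,X_{a+1:c})\big\}=rI_c.
\end{equation}
From now on $N_t$ denotes the joint state $N^{1:r}_t$, and $\kappa_t$ its transition kernel. Let $(e_y)_{y\in\mathsf Y}$ be the canonical basis of $\mathbb R^{\mathsf Y}$, and define
\[
F_n(N_n):=\frac1r\sum_{j=1}^re_{o(\omega,N^j_n)},\qquad
F_{t-1}(s,x_{t:n}):=\sum_{s'}\kappa_t(s'\mid s,x_t)\,F_t(s',x_{t+1:n}).
\]
Returning the answer of a uniformly chosen copy succeeds with probability $\pE\langle e_{f(X)},F_n(N_n)\rangle$. This equals the success probability of one copy.

The sequence $F_t(N_t,X_{t+1:n})$ is a martingale for the filtration $\sigma(X,N_{0:t})$. Thus $g_t:=\pE\|F_t(N_t,X_{t+1:n})\|^2$ is nondecreasing and, for $a<t$,
\begin{equation}\label{eq:forward}
\pE\|F_t(N_t,X_{t+1:n})-F_a(N_a,X_{a+1:n})\|^2=g_t-g_a.
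\end{equation}
Given $X$, the vector $F_n(N_n)$ is an average of $r$ independent unit vectors, so $g_n-g_0\le1/r$. By Lemma~\ref{lem:schedule}(ii),
\begin{equation}\label{eq:forwardsum}
\sum_{t=1}^n(g_t-g_{a(t)})\le L/r\le\eps^2.
\end{equation}

\smallskip\noindent\emph{Step 2: the law of the stored states.}
Apply Algorithm~\ref{alg:update} to the joint program, starting from $\Nh_0=N_0$. We claim that $(\Nh_c)_{c\in\Cc(t)}$ has the law of $(N_c)_{c\in\Cc(t)}$ for all $t$. Assume this at time $t-1$, and write $a:=a(t)$ and $\Sigma_t:=(\Nh_c)_{c\in\Cc(a)}$.

The letter $X_t$ is independent of the stored states. By Lemma~\ref{lem:schedule}(i), $(\Sigma_t,\Nh^-_t)$ therefore has the law of $((N_c)_{c\in\Cc(a)},N_t)$. By (\textbf{A1}), the pair $(X_{a+1:t},N_t)$ is independent of $N_{0:a-1}$ given $N_a$. Lines 3 and 4 of the algorithm then give
\begin{equation}\label{eq:invariance}
(\Sigma_t,\Xi_t,\Nh^-_t)\overset{d}{=}\big((N_c)_{c\in\Cc(a)},X_{a+1:t},N_t\big)\overset{d}{=}(\Sigma_t,\Xi_t,\Nh_t).
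\end{equation}
This proves the claim, and shows that the conditional laws used by the algorithm are almost surely well defined. All the variables in \eqref{eq:invariance} are independent of $X_{t+1:n}$.

\smallskip\noindent\emph{Step 3: the accumulated error.}
Set $\Phi_t:=\pE\langle e_{f(X)},F_t(\Nh_t,X_{t+1:n})\rangle$. Then $\Phi_0$ is the original success probability, and $\Phi_n$ is the success probability when the answer is read from $\Nh_n$. Define
\[
Z^-_t:=(\Sigma_t,\Nh^-_t,X_{t+1:n}),\qquad Z_t:=(\Sigma_t,\Xi_t,X_{t+1:n}).
\]
Each term of the sequence $X,Z^-_1,Z_1,\dots,Z^-_n,Z_n$ is obtained from the preceding one with fresh randomness, so this sequence is a Markov chain. Let $B^-_t:=\pE[e_{f(X)}\mid Z^-_t]$ and $B_t:=\pE[e_{f(X)}\mid Z_t]$. The Markov property gives $B_t=\pE[B^-_t\mid Z_t]$ and $B^-_{t+1}=\pE[B_t\mid Z^-_{t+1}]$. The second moments are thus nonincreasing along the sequence, and
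\begin{equation}\label{eq:backwardsum}
\sum_{t=1}^n\pE\|B^-_t-B_t\|^2=\sum_{t=1}^n\big\{\pE\|B^-_t\|^2-\pE\|B_t\|^2\big\}\le1.
\end{equation}

With $a=a(t)$, put $G^-_t:=F_t(\Nh^-_t,X_{t+1:n})$ and $G_t:=F_a(\Nh_a,(\Xi_t,X_{t+1:n}))$. These are functions of $Z^-_t$ and $Z_t$ respectively. By \eqref{eq:invariance} and \eqref{eq:forward},
\[
G_t=\pE[G^-_t\mid Z_t],\qquad\pE\|G^-_t-G_t\|^2=g_t-g_a.
\]
Averaging over the draw in line 1 gives $\Phi_{t-1}=\pE\langle e_{f(X)},G^-_t\rangle=\pE\langle B^-_t,G^-_t\rangle$. Averaging over the draw in line 4 gives $\Phi_t=\pE\langle e_{f(X)},G_t\rangle=\pE\langle B_t,G_t\rangle$. Since $(B_t,G_t)$ is the conditional mean of $(B^-_t,G^-_t)$ given $Z_t$,
\[
\Phi_{t-1}-\Phi_t=\pE\langle B^-_t-B_t,\,G^-_t-G_t\rangle.
\]
Sum over $t$ and apply the Cauchy--Schwarz inequality with \eqref{eq:forwardsum} and \eqref{eq:backwardsum}. This yields $\Phi_n\ge\Phi_0-\eps$.

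\smallskip\noindent\emph{Step 4: encoding.}
For each $\omega$, each $t$ and each value $s$ of $N_{a(t)}$, apply Theorem~\ref{thm:sfrl} to the law of $(X_{a(t)+1:t},N_t)$ given $\omega$ and $N_{a(t)}=s$. This gives a random map and a prefix code. Draw all these maps independently, and implement line 4 by applying the appropriate map to $\Xi_t$. This does not change the law of the process. Treat $\omega$, these maps and the randomness of all the other draws as the coins of a randomized program.

At time $t$, this program stores the codewords of $\Nh_c$ for $c\in\Cc(t)\setminus\{0\}$, in increasing order of $c$. They can be decoded in that order, since the code used for $\Nh_c$ is determined by the coins and $\Nh_{a(c)}$. By \eqref{eq:invariance} and \eqref{eq:copies}, the codeword of $\Nh_c$ has mean length at most $4rI_c+5$ given $\omega$. Let $R$ be the sum over $t\in[n]$ of the lengths of the stored strings. Since $r\le2L\eps^{-2}$,
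\[
\pE R\le\sum_{c=1}^nw_c\,(4r\,\pE_\omega I_c+5)\le8L\eps^{-2}nJ.
\]

Let $R_*:=8L\eps^{-3}nJ$, so that $R>R_*$ with probability at most $\eps$. Add to each state a header of $\lceil\log_2(R_*+1)\rceil\le L+R_*/n$ bits, which holds the part of $R$ accumulated so far. As soon as this quantity would exceed $R_*$, move to the empty string for the rest of the run and answer arbitrarily. For every value of the coins, the resulting program has memory $2R_*/n+L\le17L\eps^{-3}J$, where we used $J\ge1$. By Step 3 averaged over $\omega$, it is correct with probability at least $\gamma_0-2\eps$. Some value of the coins does at least as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{proof:main}

Let $W:=\{V\ge pk\}$. We may assume that $\pP(W)=e^{-\delta k}>0$, and we must show that $\kl(p,q)\le10\delta$. Since $\kl(p,q)\le\log(1/q)\le\log(1/\eta)$, we may also assume that $\delta\le\log(1/\eta)$. Set $\eps:=\eta/4$ and $K:=\lceil2/\eps^2\rceil$. With the notation of Sections~\ref{sec:markov} and~\ref{sec:kill}, define
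\[
\mathcal G:=\{o_i(M_n)=f(X)\}\setminus\Kk,\qquad\gamma_0:=\Pb(\mathcal G).
\]
The Markov program of Section~\ref{sec:kill} is correct with probability at least $\gamma_0$.

We first bound $\gamma_0$. Binary strings have a prefix code in which $s$ takes $2|s|+1$ bits. Hence $H_\pQ(M_c)\le2\pE_\pQ|M_c|+1$ and $\sum_cH_\pQ(M_c)\le n(2S+1)$. Choose the shift given by Lemma~\ref{lem:schedule} for $h_c=H_\pQ(M_c)$. Proposition~\ref{prop:kill} and Lemma~\ref{lem:schedule}(iii) give
\[
J\le L\Big[K\Big\{2\delta+\frac{4S+2}k+2\Big\}+2\log(nK)+1\Big]\le C'L\eta^{-2}\Big\{\frac Sk+\log\frac n\eta\Big\}
\]
for a universal constant $C'\ge1$. With $C:=17\cdot4^3C'$ we get $17L\eps^{-3}J\le m$. Proposition~\ref{prop:compress} then yields
\begin{equation}\label{eq:gamma0}
\gamma_0\le\suc(f,m)+2\eps=q-2\eps.
\end{equation}

We now change measure. Let $\theta\in[\eps,1]$ and $\lambda:=\log(1/\theta)$. Apply Lemma~\ref{lem:dv} to $\lambda\mathbf 1_{\mathcal G}$ with reference law $\Pb$, and to $\lambda\mathbf 1_\Kk$ with reference law $\Qb$. By Propositions~\ref{prop:markov}(ii) and~\ref{prop:kill},
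\[
\lambda\,\Qt(\mathcal G)\le6\delta+\log\Big(1-\gamma_0+\frac{\gamma_0}\theta\Big),\qquad
\lambda\,\Qt(\Kk)\le4\delta+\log\Big(1+\frac{2(1-\theta)}{K\theta}\Big).
\]
By Proposition~\ref{prop:markov}(i), $\Qt(\mathcal G)+\Qt(\Kk)\ge p$. Add the two inequalities, add $\log\theta$ to both sides, and use $2/(K\theta)\le\eps$. This gives
\[
(1-p)\log\theta\le10\delta+\log\Big[\{1-(1-\gamma_0)(1-\theta)\}\{1+\eps(1-\theta)\}\Big].
\]
The product in brackets is at most $1-(1-\gamma_0-\eps)(1-\theta)$. By \eqref{eq:gamma0}, this is at most $1-(1-q+\eps)(1-\theta)$.

Given $\theta_0\in(0,1]$, choose $\theta$ by $1-\theta=(1-\eps)(1-\theta_0)$. Then $\theta\ge\max\{\eps,\theta_0\}$. Since $q\ge\eps$, we also have $(1-q+\eps)(1-\eps)\ge1-q$. Therefore
\[
(1-p)\log\theta_0-\log\{q+(1-q)\theta_0\}\le10\delta,\qquad\theta_0\in(0,1].
\]
If $p<1$, the left-hand side equals $\kl(p,q)$ at $\theta_0=q(1-p)/\{p(1-q)\}$. If $p=1$, it tends to $\kl(1,q)$ as $\theta_0\to0$. \qed

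\subsection{Proofs of the corollaries}\label{proof:cor}

\begin{proof}[Proof of Corollary~\ref{cor:memory}]
Take $\eta=\eps/2$ in \eqref{eq:m}. If $m<\mathsf M_\eps(f)$, then $q<1-\eps/2$, and Theorem~\ref{thm:main} contradicts the hypothesis. Hence $m\ge\mathsf M_\eps(f)$, which is the stated inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:advice}]
Apply \eqref{eq:main} to each program in the family and take a union bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sources}]
Let $X'_t:=(X'_t(\vartheta))_{\vartheta\in\{0,1\}^\sigma}$ be a table of letters, where $X'_t(\vartheta)\sim\mu_t(\cdot\mid\vartheta)$ and all entries of all tables are independent. After restricting the alphabets to the supports, the law of $X'$ satisfies (\textbf{A1}). The recursion $X_t:=X'_t(\Theta_{t-1})$ defines a stream with law $\mu$. Set $f'(X'):=f(X)$.

A program for $k$ streams of $f$ with memory $S$ gives one for $f'$ with memory $S+k\sigma$ and the same law of $V$: it also stores the $k$ source states. Conversely, a program for one stream of $f'$ with memory $m$ gives a randomized program for $f$ with memory $m+\sigma$. It stores $\Theta_{t-1}$, places $X_t$ in that entry of a table, and fills the other entries with fresh draws. Given the past, this table has the law of $X'_t$, so $\suc(f',m)\le\suc(f,m+\sigma)$.

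Apply Theorem~\ref{thm:main} to $f'$. The result follows because $\kl(p,q)$ is nonincreasing in $q\le p$, and the extra $\sigma$ bits are absorbed by replacing $C$ with $C+1$.
\end{proof}

\section{Technical results}\label{sec:tech}

The first result is the strong functional representation lemma of Li and El Gamal \cite[Theorem~1 and Section~III]{lielgamal}, which sharpens \cite{harsha}.

\begin{thm}\label{thm:sfrl}
Let $(U,Y)$ take finitely many values, and set $I_2:=I(U;Y)/\log2$. There is a random map $\varphi$, independent of $U$, such that $(U,\varphi(U))$ has the law of $(U,Y)$. For each value of $\varphi$ there is a binary prefix code for $\varphi(U)$, and these codes can be chosen so that the mean codeword length, averaged over $\varphi$ and $U$, is at most
\[
I_2+\log_2(I_2+1)+5\le4I(U;Y)+5.
\]
\end{thm}

The second is the elementary half of the Gibbs variational principle.

\begin{lemma}\label{lem:dv}
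For laws $\nu,\nu'$ on a finite set and a real function $\phi$, $\ \pE_\nu\phi\le D(\nu\|\nu')+\log\pE_{\nu'}e^\phi$.
\end{lemma}

\begin{proof}
The right-hand side minus the left-hand side is the relative entropy of $\nu$ with respect to the law proportional to $e^\phi\nu'$.
\end{proof}

\end{document}
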